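# Kron Reduction in a Near-Minimal Envelope, with Applications to Interval Completion and Linear Arrangement

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Kron reduction of a network can be computed by eliminating its interior nodes one at a time. In a frontal or skyline scheme, the elimination order determines an envelope of matrix entries that must be stored. Minimizing the number of zeros inside this envelope is the classical Interval Completion problem. We show that it is exactly a deletion problem for 2-CNF formulas, because the transitivity of the order can be dropped at no loss. Three consequences follow.

1. The number of added edges in interval completion can be approximated within $O(\sqrt{\log n})$. We know of no earlier subpolynomial guarantee.
2. The same ratio holds for profile minimization and minimum linear arrangement, improving the ratio $O(\sqrt{\log n}\log\log n)$ from 2006.
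3. Interval Completion has a randomized polynomial kernel, which answers a long-standing question in parameterized complexity.

The exactness rests on a scheduling theorem of Ambühl and Mastrolilli, which we prove directly in the case needed.

## 1. Introduction

Take a graph, mark some of its nodes as boundary nodes, and eliminate the others one at a time. The final graph, the Kron reduction, does not depend on the elimination order. The intermediate graphs do, and they determine the cost of the computation. Dörfler and Bullo [13] describe how the topology evolves under elimination, and they list the synthesis of optimally sparse reduction patterns among their open problems.

This paper studies that problem for reductions that proceed along a single front. How close to the best order can a polynomial-time algorithm come, if we count only the entries that were not already in the network? If some order creates few such entries, can the problem be compressed to a small instance?

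### Electrical Networks and Frontal Kron Reduction

Let $Q$ be the conductance matrix of a resistive network with boundary nodes $\alpha$ and interior nodes $\beta$. Its Kron reduction is
$$Q_{\rm red}=Q_{\alpha\alpha}-Q_{\alpha\beta}Q_{\beta\beta}^{-1}Q_{\beta\alpha}.$$
The frontal method [16, 17] computes $Q_{\rm red}$ with one dense working matrix. A node enters the *front* as soon as one of its neighbors is eliminated, and it stays until its own elimination. Each eliminated node stores one entry for every node in the front. These entries form the *envelope*.

The branches of the network lie in the envelope under every order, so only the remaining entries can be saved. We call them the *envelope fill*. A guarantee on the total size of the envelope says little about the fill when the branches account for most of that size.

### Literature Review

Sparse reduction of resistor networks is a practical concern in chip design [23]. Without boundary nodes, minimizing the envelope fill is Interval Completion: add the fewest edges that make a graph an interval graph. This problem is NP-complete [15].

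Earlier approximation algorithms concern the *total* number of edges, also called the profile. The ratio $O(\log^2 n)$ of Ravi, Agrawal, and Klein [22] was reduced to $O(\log n)$ by Rao and Richa [21], and to $O(\sqrt{\log n}\log\log n)$ by Charikar, Hajiaghayi, Karloff, and Rao [9]. The last ratio is also the best we know for minimum linear arrangement [9, 14]. Austrin, Pitassi, and Wu [5] exclude constant ratios for interval completion under the Small Set Expansion Conjecture. They note that counting only the added edges makes approximation harder.

With the number $k$ of added edges as the parameter, Interval Completion is fixed-parameter tractable [7, 24] and has a subexponential algorithm [6]. Whether it has a polynomial kernel is a well-known open question [6, 12]. We know of no earlier solution.

The closest work in method comes from scheduling. Building on Chudak and Hochbaum [10] and on Correa and Schulz [11], Ambühl and Mastrolilli [4] proved that single-machine scheduling with precedence constraints, under the weighted completion time objective, is a special case of vertex cover. Envelope minimization can be written as such a scheduling problem. The scheduling objective, however, exceeds the envelope size by a term quadratic in $|\beta|$. Its 2-approximation therefore gives no useful guarantee for the envelope.

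### Contributions

Our first contribution is an exact formulation. The minimum envelope fill equals the minimum number of violated clauses in an explicit 2-CNF formula. Every assignment can be converted into an order that is at least as good. We prove the same for linear arrangement.

Our second contribution is the resulting algorithms. We obtain the ratio $O(\sqrt{\log n})$ for envelope fill, profile, linear arrangement, and minimum fill-in on AT-free graphs. We also obtain a randomized polynomial kernel for Interval Completion.

Several ingredients are borrowed. Lemma 3.1 can be deduced from [4]. Our proofs of Lemmas 3.1 and 3.2 use the pivoting method of Ailon, Charikar, and Newman [2], and the cancellation in Lemma 3.2 is of the kind used by Ailon and Mohri [3]. The algorithms for 2-CNF formulas come from [1] and [18].

The new step is to notice that the conflicts in the vertex cover problem contain a natural matching, which accounts for exactly the quadratic term. What remains above this matching is the envelope fill, and it is a 2-satisfiability deletion number.

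We do not settle the approximability of minimum fill-in on general graphs, where an elimination may use many fronts at once.

### Paper Organization

The rest of this section fixes notation. Section 2 defines the envelope and relates it to the classical problems. Section 3 proves the exact formulations, the approximation guarantees, and the kernel. Section 4 concludes.

### Preliminaries and Notation

*Graphs.* Let $G=(V,E)$ be a simple undirected graph with $n=|V|$ nodes. The closed neighborhood $N[v]$ consists of $v$ and its neighbors, and $N[S]=\bigcup_{v\in S}N[v]$. A *tournament* on a set $U$ is an irreflexive relation $\prec$ such that exactly one of $a\prec b$ and $b\prec a$ holds for distinct $a,b\in U$.

*Formulas.* A *constrained formula* is a 2-CNF formula whose clauses are marked *hard* or *soft*. Clauses with one literal are allowed. An assignment is *feasible* if it satisfies all hard clauses, and its *cost* is the number of soft clauses it violates.

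*Kernels.* A *randomized polynomial kernel* for a problem with parameter $k$ is a randomized polynomial-time algorithm that outputs an instance of the same problem of size $k^{O(1)}$. The output must have the same answer as the input, up to bounded error probability.

## 2. Problem Setup and Applications

### 2.1. The Envelope of an Iterative Kron Reduction

Let $\alpha\subseteq V$ be the set of boundary nodes, possibly empty, and let $\beta=V\setminus\alpha$ and $p=|\beta|$. An *order* is an enumeration $\pi=(v_1,\dots,v_p)$ of $\beta$. Eliminating a node means joining its current neighbors pairwise and deleting it.

Put $S_i=\{v_1,\dots,v_i\}$. The $i$th *front* and the *envelope* are
$$F_i=N[S_i]\setminus S_i,\qquad \operatorname{Env}(\pi)=\bigl\{\{v_i,b\}:1\le i\le p,\ b\in F_i\bigr\}.$$
The *envelope fill* $e(\pi)$ is the number of pairs in $\operatorname{Env}(\pi)$ that are not edges of $G$. We write $e^*=\min_\pi e(\pi)$.

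A pair of distinct nodes is *relevant* if it is not contained in $\alpha$. The other pairs belong to the reduced network, which does not depend on $\pi$. Let $\nu$ be the number of relevant non-edges.

**Lemma 2.1 (Structural Properties of the Envelope).** *For every order $\pi$ the following statements hold.*

1. **Containment:** *$\operatorname{Env}(\pi)$ contains every relevant edge of $G$ and every edge incident to a node when that node is eliminated.*
2. **Counting:**
$$e(\pi)=\nu-\sum_{i=1}^p\bigl|V\setminus N[S_i]\bigr|.\tag{2.1}$$
3. **Interval graphs:** *If $\alpha=\emptyset$, then $(V,\operatorname{Env}(\pi))$ is an interval supergraph of $G$. Conversely, every interval supergraph of $G$ contains the envelope of some order.*

These facts are classical, and we include the proof to fix conventions.

*Proof of Lemma 2.1.* By induction, the ends of every edge present during the elimination are joined in $G$ by a path whose inner nodes have been eliminated; compare [13, Theorem 3.4]. Hence a neighbor $b$ of $v_i$ at step $i$ is adjacent in $G$ to a node of $S_i$, and so $b\in F_i$. Every relevant edge of $G$ is still present when its first end is eliminated. This proves statement 1.

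Each relevant pair has a unique representation $\{v_i,b\}$ with $b\notin S_i$. It lies outside the envelope exactly when $b\in V\setminus N[S_i]$, and then it is a non-edge. This proves statement 2.

For statement 3, give $v_j$ the interval $[h(j),j]$, where $h(j)$ is the least index of a node in $N[v_j]$. For $i<j$, the intervals of $v_i$ and $v_j$ meet if and only if $h(j)\le i$, that is, if and only if $v_j\in F_i$.

Conversely, take intervals $[l_v,r_v]$ representing a supergraph of $G$, and order the nodes by right endpoint. If $v_j\in F_i$, then $j>i$ and $v_j$ is adjacent to some $v_h$ with $h\le i$. Thus $l_{v_j}\le r_{v_h}\le r_{v_i}\le r_{v_j}$, so the intervals of $v_i$ and $v_j$ meet. ∎

### 2.2. Interval Completion and Profile Minimization

For $\alpha=\emptyset$, Lemma 2.1 shows that $e^*$ is the least number of edges whose addition makes $G$ an interval graph. The problem Interval Completion asks whether $e^*\le k$. The *profile* of an order is $|\operatorname{Env}(\pi)|$, which equals $e(\pi)$ plus the number of relevant edges.

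### 2.3. Minimum Fill-In

A general sparse solver stores only the edges that elimination actually creates. For $\alpha=\emptyset$, the least number of such edges is the *minimum fill-in* of $G$. It equals the least number of edges whose addition makes $G$ chordal. Natanzon, Shamir, and Sharan [20] approximate it within eight times the optimum; see also [8].

A graph is *AT-free* if it has no three pairwise nonadjacent nodes such that each two are joined by a path avoiding the closed neighborhood of the third. This class contains the complements of bipartite graphs, on which minimum fill-in is already NP-hard [25].

### 2.4. Multi-Terminal Elements and Linear Arrangement

Suppose a circuit consists of $m$ elements with nonempty terminal sets $T_1,\dots,T_m\subseteq V$, where repetitions are allowed. Given an enumeration $\sigma$ of $V$, let $\operatorname{gap}_\sigma(T)$ be the number of nodes outside $T$ that lie between two nodes of $T$. Put
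$$g(\sigma)=\sum_{j=1}^m\operatorname{gap}_\sigma(T_j),\qquad g^*=\min_\sigma g(\sigma).$$
Then $g^*$ is the least number of zeros of the incidence matrix that must be changed to ones to obtain the consecutive-ones property. If the $T_j$ are the edges of a graph, then $g(\sigma)+m$ is the total edge length, which is the objective of *minimum linear arrangement*.

## 3. Optimal Reduction Orders

### 3.1. Preliminary Results on Untangling

The two lemmas below turn pairwise consistent data into a linear order without loss.

Let $I$ and $U$ be finite sets, and let $N_a\subseteq U$ be given for each $a\in I$. A family $(R_a)_{a\in I}$ of subsets of $U$ is *compatible* if
$$N_a\cap R_c=\emptyset\quad\text{or}\quad N_c\cap R_a=\emptyset\qquad\text{for all }a,c\in I.\tag{3.1}$$
The case $a=c$ is included, so $N_a\cap R_a=\emptyset$.

**Lemma 3.1 (Untangling of Compatible Families).** *Given a compatible family, one can compute in deterministic polynomial time an enumeration $a_1,a_2,\dots$ of $I$ such that*
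$$\sum_{i}\bigl|U\setminus(N_{a_1}\cup\dots\cup N_{a_i})\bigr|\ \ge\ \sum_{a\in I}|R_a|.\tag{3.2}$$

*Proof.* We use induction on $|I|$; the case $I=\emptyset$ is trivial. Fix a pivot $u\in I$. Call $a\ne u$ *early for $u$* if $N_a\cap R_u=\emptyset$, and *late for $u$* otherwise. Form two smaller instances:

- the early indices, with ground set $U\setminus R_u$ and sets $N_a$ and $R_a\setminus R_u$;
- the late indices, with ground set $R_u$ and sets $N_a\cap R_u$ and $R_a\cap R_u$.

Both families are compatible, since passing to subsets preserves (3.1). Enumerate both instances by induction. List the early indices first, then $u$, and then the late indices.

The sets $N_a$ of the early indices and the set $N_u$ all avoid $R_u$. Hence the term of (3.2) at an early index equals $|R_u|$ plus the corresponding term of the early instance. The term at $u$ is at least $|R_u|$. The term at a late index is at least the corresponding term of the late instance. The left side of (3.2) is therefore at least
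$$\sum_{a\text{ early}}|R_a\cup R_u|+|R_u|+\sum_{a\text{ late}}|R_a\cap R_u|=\sum_{a\in I}|R_a|+\Delta(u),$$
where
$$\Delta(u)=\sum_{a\text{ early for }u}|R_u\setminus R_a|-\sum_{a\text{ late for }u}|R_a\setminus R_u|.$$

If $a$ is late for $u$, then (3.1) shows that $u$ is early for $a$. So each negative term $-|R_a\setminus R_u|$ of $\Delta(u)$ is cancelled by the term $+|R_a\setminus R_u|$ of $\Delta(a)$. Distinct negative terms use distinct positive terms. Thus $\sum_u\Delta(u)\ge0$, and some pivot has $\Delta(u)\ge0$.

The algorithm computes all values $\Delta(u)$, selects such a pivot, and recurses. Each index serves as a pivot once, so the running time is polynomial. ∎

Now let $\prec$ be a tournament on $U$. A *left demand* is a pair $(A,T)$ of subsets of $U$ with $a\prec t$ for all $a\in A$ and $t\in T$. Its *score* in an enumeration of $U$ is the number of elements placed strictly before every element of $T$. *Right demands* and their scores are defined with both $\prec$ and the enumeration reversed.

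**Lemma 3.2 (Untangling of Tournaments).** *Given a tournament and a list of left and right demands $(A_j,T_j)$, one can compute in deterministic polynomial time an enumeration of $U$ with total score at least $\sum_j|A_j|$.*

*Proof.* We use induction on $|U|$; the case $U=\emptyset$ is trivial. For a pivot $u$, put $U^-=\{x:x\prec u\}$ and $U^+=\{x:u\prec x\}$. We list $U^-$, then $u$, then $U^+$. Each left demand $(A,T)$ is passed to one side.

- If $u\in A$, then $T\subseteq U^+$, and we pass $(A\cap U^+,T)$ to $U^+$. The score of $(A,T)$ is $|U^-|+1$ plus the score of the new demand. We record the gain
$$|U^-|+1+|A\cap U^+|-|A|=|U^-\setminus A|.$$
- If $u\notin A$, we pass $(A\cap U^-,T\cap U^-)$ to $U^-$. The score of $(A,T)$ is at least that of the new demand. We record the gain
$$|A\cap U^-|-|A|=-|A\cap U^+|.$$

Right demands are treated symmetrically. By induction on $U^-$ and $U^+$, the total score is at least $\sum_j|A_j|$ plus the total recorded gain.

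For a fixed left demand, the gains summed over all pivots equal
$$\bigl|\{(x,a):x\notin A,\ a\in A,\ x\prec a\}\bigr|-\bigl|\{(x,a):x\notin A,\ a\in A,\ x\prec a\}\bigr|=0.$$
The first count comes from the pivots $a\in A$, and the second from the pivots $x\notin A$. The same holds for right demands. Hence some pivot has nonnegative total gain. We select it and recurse, which takes polynomial time. ∎

### 3.2. Exact Formulations

The constrained formula $\Phi(G,\alpha)$ has a variable $y_{ab}$ for each $a\in\beta$ and $b\in V\setminus N[a]$. Its intended meaning is that $b$ has not yet entered the front when $a$ is eliminated.

- *Hard clauses:* $\neg y_{ab}\vee\neg y_{cd}$ whenever $d\in N[a]$ and $b\in N[c]$.
- *Soft clauses:* one for each relevant non-edge $\{a,b\}$. It is $y_{ab}\vee y_{ba}$ if $a,b\in\beta$, and it is $y_{ab}$ if $a\in\beta$ and $b\in\alpha$.

The constrained formula $\Psi(T_1,\dots,T_m)$ has a variable $t_{ab}$ for each pair of distinct nodes, where $t_{ba}$ denotes the literal $\neg t_{ab}$. It also has variables $\ell_{jc}$ and $r_{jc}$ for each $j$ and each $c\notin T_j$.

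- *Hard clauses:* $\neg\ell_{jc}\vee t_{cs}$ and $\neg r_{jc}\vee t_{sc}$ for all $s\in T_j$.
- *Soft clauses:* $\ell_{jc}\vee r_{jc}$.

**Theorem 3.3 (Exactness of the 2-CNF Formulations).** *The following statements hold.*

1. **Envelope fill:** *The minimum cost of $\Phi(G,\alpha)$ equals $e^*$. From a feasible assignment of cost $\kappa$, one can compute in deterministic polynomial time an order $\pi$ with $e(\pi)\le\kappa$.*
2. **Arrangement:** *The minimum cost of $\Psi(T_1,\dots,T_m)$ equals $g^*$. From a feasible assignment of cost $\kappa$, one can compute in deterministic polynomial time an enumeration $\sigma$ with $g(\sigma)\le\kappa$.*

Neither formula enforces transitivity, and both have feasible assignments that come from no order. For example, let $G$ be the cycle on $\mathbb Z_7$ with $\alpha=\emptyset$, and set exactly the variables $y_{a,a+2}$ to true. We have $c+2\in N[a]$ only if $a-c\in\{1,2,3\}$, and this cannot hold for both $a-c$ and $c-a$. So the assignment is feasible, although no order puts every $a$ before $a+2$. The theorem says that such cyclic assignments never beat the best order.

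*Proof of Theorem 3.3.* For statement 1, identify an assignment with the sets $R_a=\{b:y_{ab}\text{ is true}\}$ for $a\in\beta$. Put $N_a=N[a]$ and $U=V$. A hard clause is violated exactly when there are $a,c$ with some $d\in N_a\cap R_c$ and some $b\in N_c\cap R_a$. Hence feasible assignments correspond to compatible families.

For nonadjacent distinct $a,b\in\beta$, the choice $c=b$ and $d=a$ gives the hard clause $\neg y_{ab}\vee\neg y_{ba}$. So under a feasible assignment, each soft clause contains at most one true variable. Every variable occurs in exactly one of the $\nu$ soft clauses. The cost is therefore
$$\kappa=\nu-\sum_{a\in\beta}|R_a|.\tag{3.3}$$
Lemma 3.1 together with (2.1) now yields an order with $e(\pi)\le\kappa$.

Conversely, given an order, put $R_{v_i}=V\setminus N[S_i]$. For $h\le i$ we have $N[v_h]\cap R_{v_i}=\emptyset$, so this family is compatible. By (2.1) and (3.3), its cost is $e(\pi)$. This proves statement 1.

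For statement 2, a feasible assignment defines a tournament, with $a\prec b$ when $t_{ab}$ is true. Put
$$A_j=\{c:\ell_{jc}\text{ is true}\},\qquad B_j=\{c:r_{jc}\text{ is true}\}.$$
The hard clauses say that $(A_j,T_j)$ is a left demand and $(B_j,T_j)$ is a right demand. Since $T_j\ne\emptyset$, the sets $A_j$ and $B_j$ are disjoint, and so
$$\kappa=\sum_j\bigl(n-|T_j|-|A_j|-|B_j|\bigr).$$
In any enumeration $\sigma$, the scores of these two demands add up to $n-|T_j|-\operatorname{gap}_\sigma(T_j)$. Lemma 3.2 therefore yields an enumeration with $g(\sigma)\le\kappa$.

Conversely, given $\sigma$, let $t_{ab}$ record whether $a$ precedes $b$. Let $\ell_{jc}$ and $r_{jc}$ record whether $c$ precedes, respectively follows, all of $T_j$. This assignment is feasible and has cost $g(\sigma)$. ∎

### 3.3. Approximation of Optimal Orders

**Theorem 3.4 (Approximation Guarantees).** *There are randomized polynomial-time algorithms that achieve the following with high probability.*

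1. **Envelope fill:** *For every graph $G$ and boundary set $\alpha$, an order with $e(\pi)\le O(\sqrt{\log n})\,e^*$. In particular, the number of added edges in interval completion is approximable within $O(\sqrt{\log n})$.*
2. **Profile:** *An order whose profile is within a factor $O(\sqrt{\log n})$ of the minimum.*
3. **Arrangement:** *An enumeration with $g(\sigma)\le O(\sqrt{\log(n+m)})\,g^*$. In particular, minimum linear arrangement is approximable within $O(\sqrt{\log n})$.*
4. **Fill-in:** *For every AT-free graph, an order whose fill-in is within a factor $O(\sqrt{\log n})$ of the minimum.*

Under the Small Set Expansion Conjecture, the ratios in statements 1 and 2 cannot be made constant [5]. Any improvement in the approximation of 2-CNF deletion carries over to all four statements.

To prove Theorem 3.4, we recall one algorithm and a standard reduction.

**Lemma 3.5 (Approximate 2-CNF Deletion, [1]).** *There is a randomized polynomial-time algorithm with the following guarantee. Given a 2-CNF formula in $M$ variables, it finds with high probability an assignment that violates at most $O(\sqrt{\log M})$ times the minimum number of clauses.*

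**Lemma 3.6 (Removal of Hard Clauses).** *Given a constrained formula and one feasible assignment, one can construct in polynomial time an ordinary 2-CNF formula whose minimum number of violated clauses equals the minimum cost. Any assignment violating $\kappa$ of its clauses can be converted in polynomial time into a feasible assignment of cost at most $\kappa$.*

*Proof.* Let $W$ be one more than the number of soft clauses, and keep the soft clauses. Replace each hard clause $x\vee y$ by the clauses $x\vee z_i$ and $\neg z_i\vee y$ for $i=1,\dots,W$, using new variables $z_i$.

A feasible assignment extends to one that satisfies all new clauses. An assignment that violates a hard clause violates at least $W$ new clauses. In that case we replace it by the given feasible assignment, whose cost is less than $W$. ∎

*Proof of Theorem 3.4.* Setting all $y_{ab}$ to false is feasible for $\Phi$. Setting all $\ell_{jc}$ and $r_{jc}$ to false is feasible for $\Psi$. Lemma 3.6 turns these formulas into ordinary ones of size polynomial in $n$ and in $n+m$, respectively.

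Apply Lemma 3.5, convert the result into a feasible assignment, and then apply Theorem 3.3. This proves the bounds on $e(\pi)$ and $g(\sigma)$. The profile and the total edge length are obtained from these quantities by adding nonnegative constants, so they inherit the ratios. For a graph we have $m\le n^2$. This proves statements 1 to 3.

For statement 4, let $\alpha=\emptyset$. Möhring [19] proved that every inclusion-minimal chordal supergraph of an AT-free graph is an interval graph. By Lemma 2.1, statement 3, the number $e^*$ is then at most the minimum fill-in. By Lemma 2.1, statement 1, the fill-in of an order $\pi$ is at most $e(\pi)$. The order from statement 1 of the theorem therefore has the required guarantee. ∎

### 3.4. Compression of Instances with Small Fill

**Theorem 3.7 (Polynomial Kernel).** *Interval Completion, parameterized by the number $k$ of added edges, has a randomized polynomial kernel. The same holds for deciding whether $e^*\le k$ in a network with boundary nodes.*

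It matters here that Theorem 3.3 preserves the optimum exactly, with no additive offset. The parameter of the formula is then $k$ itself. The resulting kernel is an equivalent instance and need not be a subnetwork of the input.

For the proof we recall the problem Almost 2-SAT. It asks whether some assignment violates at most $k$ clauses of a given 2-CNF formula.

**Lemma 3.8 (Kernel for Almost 2-SAT, [18]).** *Almost 2-SAT, parameterized by $k$, has a randomized polynomial kernel.*

*Proof of Theor 3.7.* Given $(G,\alpha,k)$, apply Lemma 3.6 to $\Phi(G,\alpha)$. By Theorem 3.3, the resulting formula has an assignment violating at most $k$ clauses if and only if $e^*\le k$. Lemma 3.8 replaces it by an instance of Almost 2-SAT of size $k^{O(1)}$ that has the same answer, up to bounded error.

Almost 2-SAT is in NP, and Interval Completion is NP-complete [15, Problem GT35]. A polynomial-time many-one reduction therefore maps the small instance to an equivalent instance of Interval Completion. Its size is again $k^{O(1)}$. By Lemma 2.1, it is also an instance of the network problem, with an empty boundary. ∎

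## 4. Conclusions

The best order for a frontal Kron reduction is determined by pairwise constraints alone. These constraints form a 2-CNF formula whose deletion number is the minimum envelope fill. This gives an $O(\sqrt{\log n})$ approximation for that fill, improves the known ratios for profile minimization and linear arrangement, and yields a randomized polynomial kernel for Interval Completion.

Three questions remain open. The algorithm of [1] uses semidefinite programming, so our method is not yet practical for large networks, although the untangling step is combinatorial and works with any solver for the formula. The kernel is randomized and indirect, and a deterministic one based on graph reduction rules would be more informative. Finally, a general sparse elimination follows a tree, in which two nodes may be incomparable. Our formula does not express this third possibility, and we do not know whether minimum fill-in has a polylogarithmic approximation on all graphs.
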